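\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{theorembg}{The Bourgain--Garaev bound}
\newcommand{\pr}{\mathbb{P}_q}
\numberwithin{equation}{section}

\begin{document}

\title{Large values of very short Kloosterman sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a prime. The work of Karatsuba, Korolev, and Bourgain and Garaev gives cancellation in the Kloosterman sum $\sum_{n\le N}e(a\bar n/q)$ once $\log N$ exceeds $(\log q)^{2/3+\varepsilon}$. We find the exact size of the largest such sum at the much smaller lengths where cancellation begins. If $N=(\log q)^u$, then the maximum over $a$ of its modulus is $(\rho(u)+o(1))N$, where $\rho$ is the Dickman function. The corresponding statement for character sums is a conjecture of Granville and Soundararajan. We also determine the frequency of large values up to this maximum: for fixed $v>\max(1,u)$, the modulus is at least $\rho(v)N$ for a proportion $\exp(-N^{1/v+o(1)})$ of the residues $a$. The proofs are unconditional.
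\end{abstract}

\maketitle

\section{Introduction}

In 1926 Kloosterman \cite{Kl} introduced, in his work on quaternary quadratic forms, exponential sums involving the inverse $\bar n$ of an integer $n$ modulo $q$. We are concerned with the incomplete sums
$$
S_q(a;N):=\sum_{\substack{n\le N\\ (n,q)=1}}e\Big(\frac{a\bar n}{q}\Big),\qquad e(t)=e^{2\pi i t},
$$
where $(a,q)=1$ and $N$ is a positive integer. For prime $q$ and $N<q$, Weil's bound implies that $S_q(a;N)\ll\sqrt q\log q$, which says nothing when $N\le\sqrt q$. In the 1990's Karatsuba \cite{Ka} found an elementary method, based on counting congruences between sums of reciprocals of primes, that applies to far shorter sums. It was developed by Korolev \cite{Ko1}, and then by Bourgain and Garaev \cite{BG}, who proved the following.

\begin{theorembg}
Let $q$ be a large prime and $2\le N<q$. Then
\begin{equation}\label{BG}
\max_{(a,q)=1}|S_q(a;N)|\ll N\,\frac{(\log q)(\log\log q)^3}{(\log N)^{3/2}}.
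\end{equation}
\end{theorembg}

Korolev \cite{Ko2} later lowered the power of $\log\log q$. These bounds are non-trivial for $\log N>(\log q)^{2/3+\varepsilon}$, and we know of no published estimate, valid for all primes $q$ and all $a$, that lowers the exponent $2/3$.

Character sums suggest what to expect for smaller $N$. Let $P(n)$ be the largest prime factor of $n$, with $P(1)=1$, and call $n$ \emph{$y$-smooth} if $P(n)\le y$. The proportion of $N^{1/u}$-smooth integers up to $N$ tends to $\rho(u)$. Here $\rho$ is the Dickman function, that is, the continuous function with $\rho(u)=1$ on $[0,1]$ and $u\rho'(u)=-\rho(u-1)$ for $u>1$. Granville and Soundararajan \cite{GS} showed that for $N=(\log q)^u$ there are non-principal characters $\chi$ modulo a large prime $q$ with $|\sum_{n\le N}\chi(n)|\ge(\rho(u)+o(1))N$. They conjectured that at these lengths only the $(\log q)^{1+o(1)}$-smooth integers contribute to a character sum, so that $\rho(u)$ is the true constant. Under the Generalized Riemann Hypothesis they proved this with $(\log q)^{2+o(1)}$ in place of $(\log q)^{1+o(1)}$.

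Although $e(a\bar n/q)$ is not multiplicative, we show that the law predicted for characters holds for Kloosterman sums.

\begin{theorem}\label{thm:max}
Let $q$ be a prime and $3\le N<q$. Then
$$
\max_{(a,q)=1}|S_q(a;N)|=\rho\Big(\frac{\log N}{\log\log q}\Big)N+O\Big(\frac{N}{(\log N)^{1/16}}\Big),
$$
where the implied constant is absolute.
\end{theorem}

For example, the largest sum of length $(\log q)^2$ has modulus $(1-\log2+o(1))N$. The theorem also shows that, as $N\to\infty$, the sums are uniformly $o(N)$ if and only if $\log N/\log\log q\to\infty$.

Our second result says how often a given proportion of the trivial bound is reached. We write $\pr$ for the uniform probability measure on the reduced residues $a$ modulo $q$.

\begin{theorem}\label{thm:tail}
Fix $v>1$ and $0<\varepsilon<1$. Let $N$ be large in terms of $v$ and $\varepsilon$, and let $q$ be a prime with $N\le(\log q)^{v-\varepsilon}$. Then
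$$
\pr\big(|S_q(a;N)|\ge\rho(v)N\big)=\exp\Big(-N^{1/v+O_v((\log N)^{-1/16})}\Big).
$$
\end{theorem}

The exponent $v$ in the range of $N$ cannot be increased: by Theorem \ref{thm:max} the event is empty when $N$ is large and $(\log q)^{v+\varepsilon}\le N<q$. The same argument evaluates the high moments, and the largest discrepancy of the fractions $a\bar n/q$.

\begin{corollary}\label{cor:moments}
Let $q$ be a prime and $3\le N<q$. Uniformly for real $k\ge2$ we have
$$
\bigg(\frac1{q-1}\sum_{a=1}^{q-1}|S_q(a;N)|^k\bigg)^{1/k}
=\rho\Big(\frac{\log N}{\log\min(k,\log q)}\Big)N+O\Big(\frac{N}{(\log N)^{1/16}}\Big).
$$
\end{corollary}

\begin{corollary}\label{cor:disc}
Let $q$ be a prime and $3\le N<q$. With $I$ running over the subintervals of $[0,1)$, we have
$$
\max_{(a,q)=1}\sup_I\bigg|\frac1N\#\Big\{n\le N:\Big\{\frac{a\bar n}{q}\Big\}\in I\Big\}-|I|\bigg|
=\rho\Big(\frac{\log N}{\log\log q}\Big)+O\Big(\frac{\log\log N}{(\log N)^{1/16}}\Big).
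$$
\end{corollary}

The upper bound in Theorem \ref{thm:max} remains true for composite $q$, and with multiplicative coefficients of modulus at most $1$. This follows from Theorem \ref{thm:smooth} below.

To prove the upper bounds we write $e(a\bar n/q)=e(x/n)$ for a suitable real $x$, and extract three small prime factors $m<\ell<d$ from a typical $n$. We use Karatsuba's count of sums of reciprocals modulo the small prime $\ell$, rather than modulo $q$. It shows that a large sum over $m$ confines a certain integer, depending on $d$, to few residue classes modulo $\ell$. Two values of $d$ must then give the same class for very many $\ell$, as in Gallagher's larger sieve \cite{Ga}. This forces $n/(m\ell d)$ to divide one of a small number of non-zero integers of size at most $qN^2$. Such an integer has $O(\log q)$ prime factors, and this is the source of the smoothness parameter $\log q$.

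We have not optimized the exponent $1/16$, and \eqref{BG} remains stronger when $N$ is a power of $q$. The main term in Theorem \ref{thm:max} dominates only when $\log N/\log\log q$ is bounded or grows slowly. Beyond that range we obtain an upper bound, but not the order of magnitude of the maximum.

\section{Main ingredients and further results}\label{sec:ingredients}

All our statements are trivial for bounded $N$, so from now on $N$ is sufficiently large. We put
\begin{equation}\label{parameters}
\delta:=(\log N)^{-1/16},\qquad D:=N^{\delta}=\exp(\delta^{-15}).
\end{equation}

We first record what we need about the number $\Psi(N,y)$ of $y$-smooth integers up to $N$. Let $R(\alpha)=\rho(1/\alpha)$ for $\alpha>0$, and $R(0)=0$. On $(0,1)$ the derivative $R'(\alpha)=\rho(1/\alpha-1)/\alpha$ is positive, continuous and bounded, while $R=1$ on $[1,\infty)$. In particular $R$ is Lipschitz. Uniformly for $2\le y\le N$ one has $\Psi(N,y)=N\rho(\log N/\log y)+O(N/\log y)$; see \cite[Chapter III.5]{Te}. Hence
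\begin{equation}\label{Psi}
\Psi(N,y)=R\Big(\frac{\log y}{\log N}\Big)N+O(\delta N)\qquad(y\ge1).
\end{equation}
Indeed, this is clear for $y\ge D$, and for $y<D$ both sides are $O(\delta N)$ by monotonicity. It follows that
\begin{equation}\label{Lipschitz}
\Psi(N,y')=\Psi(N,y)+O(\delta N)\qquad(1\le y\le y'\le D^4y).
\end{equation}

The size of $S_q(a;N)$ is controlled by the following quantity. Let $q\ge N$ and $(a,q)=1$. Let $\mathcal H(a)$ be the set of integers $h$ with $0<|h|\le qN^2$ such that $h\equiv ab\pmod q$ for some integer $1\le b\le D$. We define
$$
\nu(a):=1+\max_{h\in\mathcal H(a)}\#\{p\le N:\ p\mid h\}.
$$
A non-zero integer $h$ has at most $\log|h|/\log2$ prime factors, so
\begin{equation}\label{trivialnu}
\nu(a)\le5\log q.
\end{equation}
Our principal estimate says that the integers with a prime factor somewhat larger than $\nu(a)$ make a negligible contribution. Its proof is given in Section \ref{sec:smooth}.

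\begin{theorem}\label{thm:smooth}
Let $q\ge N$ be any integer and $(a,q)=1$. Let $f$ be a multiplicative function with $|f|\le1$. Then for every $y\ge D^3\nu(a)$ we have
$$
\sum_{\substack{n\le N,\ (n,q)=1\\ P(n)>y}}f(n)e\Big(\frac{a\bar n}{q}\Big)\ll\delta N,
$$
with an absolute implied constant.
\end{theorem}

For most $a$ the bound \eqref{trivialnu} is far from the truth. We quantify this in Section \ref{sec:nu}.

\begin{proposition}\label{prop:nu}
Let $q>N$ be a prime. For all $y\ge D$ we have $\pr(\nu(a)>y)\le e^{-y}$.
\end{proposition}

Theorem \ref{thm:smooth} rests on an inverse theorem for trilinear sums, which we establish in Section \ref{sec:trilinear}. There is no restriction in it on the size of the real number $\xi$.

\begin{proposition}\label{prop:trilinear}
Let $\exp(\delta^{-2})\le Q\le\exp(\delta^{-3})$. Suppose that
\begin{itemize}
\item $\mathcal M$ is a set of at least $\delta^{-11}$ primes in $(\delta^{-3},\exp(\delta^{-2})]$;
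\item $\mathcal Q$ is a set of at least $\delta^5Q$ primes in $(Q,2Q]$;
\item $\mathcal D$ is a set of at least $\exp(2\delta^{-13})$ integers in $[1,D]$.
\end{itemize}
Let $\xi$ be real, let $|\alpha_m|\le1$ for $m\in\mathcal M$, and assume that
\begin{equation}\label{large}
\sum_{d\in\mathcal D}\sum_{\ell\in\mathcal Q}\bigg|\sum_{m\in\mathcal M}\alpha_m\,e\Big(\frac{\xi}{m\ell d}\Big)\bigg|\ge4\delta\,|\mathcal M||\mathcal Q||\mathcal D|.
\end{equation}
Then there are integers $b$ and $w$, with $1\le b\le D$ and $|w-b\xi|\le D^2$, such that $w$ is divisible by at least $Q^{2/3}$ primes of $\mathcal Q$.
\end{proposition}

We begin by deducing the results of the introduction from Theorem \ref{thm:smooth} and Proposition \ref{prop:nu}.

\section{Size and frequency of large values: Proof of Theorems \ref{thm:max} and \ref{thm:tail}}\label{sec:main}

Both theorems and their corollaries come from the following pair of inequalities.

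\begin{proposition}\label{prop:twosided}
There is an absolute constant $C$ such that the following hold for every prime $q>N$.
\begin{enumerate}
\item[(i)] If $y\ge D$, then
$$\pr\big(|S_q(a;N)|>\Psi(N,y)+C\delta N\big)\le e^{-y}.$$
If also $y\ge5\log q$, then this probability is zero.
\item[(ii)] If $D\le y\le\log q$, then
$$\pr\big(|S_q(a;N)|\ge\Psi(N,y)-C\delta N\big)\ge e^{-y}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y\ge D$, and put $z=y/D$. Suppose that $\nu(a)\le y$. By Theorem \ref{thm:smooth}, the integers with $P(n)>D^3y$ contribute $O(\delta N)$ to $S_q(a;N)$. By \eqref{Lipschitz}, there are $O(\delta N)$ integers $n\le N$ with $z<P(n)\le D^3y$. Therefore
\begin{equation}\label{onlysmooth}
S_q(a;N)=\sum_{\substack{n\le N\\ P(n)\le z}}e\Big(\frac{a\bar n}{q}\Big)+O(\delta N)\qquad\text{whenever }\nu(a)\le y.
\end{equation}
The sum on the right has modulus at most $\Psi(N,y)$. Part (i) now follows from Proposition \ref{prop:nu} and \eqref{trivialnu}.

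For part (ii), let $L$ be the least common multiple of the $z$-smooth integers up to $N$. Then $L\le N^z$. Since $D\ge4\log N$, we get
$$
NL\le N^{2z}\le e^{y/2}\le\sqrt q.
$$
Consider the positive multiples $a$ of $L$ with $a\le q/N$. They are distinct reduced residues, and there are at least $\frac12qe^{-y/2}$ of them. If $n\le N$ is $z$-smooth, then $n$ divides $a$, and so $a\bar n\equiv a/n\pmod q$. Thus
\begin{equation}\label{nearzero}
0<\Big\{\frac{a\bar n}{q}\Big\}\le\frac1N\qquad(n\le N,\ P(n)\le z).
\end{equation}
By Proposition \ref{prop:nu}, at least $\frac12qe^{-y/2}-qe^{-y}\ge qe^{-y}$ of these $a$ satisfy $\nu(a)\le y$. For each of them, \eqref{onlysmooth}, \eqref{nearzero} and \eqref{Lipschitz} give
$$
S_q(a;N)=\Psi(N,z)+O(\delta N)=\Psi(N,y)+O(\delta N),
$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
By \eqref{Psi}, it is enough to show that the maximum is $\Psi(N,\log q)+O(\delta N)$. The upper bound follows from \eqref{Lipschitz} and part (i) of Proposition \ref{prop:twosided}, with $y=D\log q$. If $\log q<D$ then $\Psi(N,\log q)\ll\delta N$, and the lower bound is trivial. Otherwise it follows from part (ii) with $y=\log q$.
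\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
The hypotheses imply that $N<q$. Put $y_\pm=N^{1/v\pm B\delta}$. Since $R'$ is positive and continuous at $1/v$, by \eqref{Psi} we may choose $B=B(v)$ so that
$$
\Psi(N,y_-)+C\delta N<\rho(v)N\le\Psi(N,y_+)-C\delta N
$$
for all large $N$. For such $N$ we also have $D\le y_-\le y_+\le N^{1/(v-\varepsilon)}\le\log q$. Proposition \ref{prop:twosided} then shows that the probability in question lies between $e^{-y_+}$ and $e^{-y_-}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moments}]
Denote the left-hand side by $M_k$, and put $t=\min(k,\log q)$. We must show that $M_k=\Psi(N,t)+O(\delta N)$. If $t=\log q$, the upper bound follows from Theorem \ref{thm:max}. If $t=k$, then Minkowski's inequality and Proposition \ref{prop:twosided}(i) with $y=kD$ give
$$
M_k\le\Psi(N,kD)+C\delta N+Ne^{-D}=\Psi(N,t)+O(\delta N).
$$
The lower bound is trivial if $t<D^2$. Otherwise we apply Proposition \ref{prop:twosided}(ii) with $y=t/D$. As $y/k\le1/D$, we obtain
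$$
M_k\ge e^{-y/k}\big(\Psi(N,y)-C\delta N\big)=\Psi(N,t)+O(\delta N).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disc}]
Let $y=5D^3\log q$. By \eqref{trivialnu}, Theorem \ref{thm:smooth} applies with this $y$ to each of the residues $ja$ with $1\le j\le1/\delta$. The Erd\H{o}s--Tur\'an inequality then gives
$$
\sum_{\substack{n\le N\\ P(n)>y}}\Big(\mathbf 1_I\big(\{a\bar n/q\}\big)-|I|\Big)\ll\delta N+\sum_{j\le1/\delta}\frac{\delta N}{j}\ll\delta N\log\log N.
$$
The remaining $n$ contribute at most $\Psi(N,y)=\Psi(N,\log q)+O(\delta N)$ in absolute value. This proves the upper bound. For the lower bound we may assume that $\log q\ge D$. We then take $I=[0,1/N]$ and a residue $a$ satisfying \eqref{nearzero} with $z=(\log q)/D$.
\end{proof}

\section{Multiples with many prime factors: Proof of Proposition \ref{prop:nu}}\label{sec:nu}

\begin{proof}[Proof of Proposition \ref{prop:nu}]
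Let $s=\lfloor y\rfloor$. If $\nu(a)>y$, then some $h\in\mathcal H(a)$ is divisible by $s$ distinct primes up to $N$. The number of integers $0<|h|\le qN^2$ with this property is at most
$$
\sum_{p_1<\dots<p_s\le N}\frac{2qN^2}{p_1\cdots p_s}\le\frac{2qN^2}{s!}\bigg(\sum_{p\le N}\frac1p\bigg)^s\le2qN^2\Big(\frac{2e\log\log N}{s}\Big)^s.
$$
Since $q$ is a prime larger than $D$, the congruence $h\equiv ab\pmod q$ determines $a$ from $h$ and $b$. Hence
$$
\pr(\nu(a)>y)\le4DN^2\Big(\frac{2e\log\log N}{s}\Big)^s\le N^3e^{-3s}\le e^{-y},
$$
because $y\ge D=\exp((\log N)^{15/16})$.
\end{proof}

\section{Reduction to smooth numbers: Proof of Theorem \ref{thm:smooth}}\label{sec:smooth}

The argument has two steps. First we partition almost all integers up to $N$ into product sets to which Proposition \ref{prop:trilinear} applies. Then we show that the product sets without cancellation contain few integers with a large prime factor.

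\subsection{A partition into product sets}
We restrict to integers having a prime factor in each of several prescribed ranges, a device familiar from \cite{Ko1} and \cite{BG}. Our ranges are
\begin{gather*}
\mathcal R_1=\big(\exp(\delta^{-1}),\exp(\delta^{-2})\big],\qquad
\mathcal R_2=\big(\exp(\delta^{-2}),\exp(\delta^{-3})\big],\\
\mathcal R_3=\big(\exp(\delta^{-14}),\exp(\delta^{-15})\big].
\end{gather*}
They are disjoint and contained in $[1,D]$. Cut each range into consecutive intervals $(Y,Y']$ with $1+\delta\le Y'/Y\le1+3\delta$, and call the set of primes in such an interval a \emph{block}. Since $\delta\ge1/\log Y$, the prime number theorem with the classical error term shows that the block $I$ of $(Y,Y']$ satisfies
\begin{equation}\label{block}
\frac{\delta Y}{2\log Y}\le|I|\le\frac{4\delta Y}{\log Y}.
\end{equation}

Choose a block $I_j$ in $\mathcal R_j$ for $j=1,2,3$. Let $n_0$ be a positive integer which, for each $j$, has no prime factor in $I_j$ or in any earlier block of $\mathcal R_j$. We call the set
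\begin{equation}\label{box}
\mathcal B=\{m\ell d\,n_0:\ m\in I_1,\ \ell\in I_2,\ d\in I_3\}
\end{equation}
a \emph{box}. It has $|I_1||I_2||I_3|$ elements.

\begin{lemma}\label{lem:boxes}
The boxes are pairwise disjoint. Those contained in $[1,N]$ cover all but $O(\delta N)$ of the integers up to $N$.
\end{lemma}

\begin{proof}
If $n\in\mathcal B$, then $I_j$ is the first block of $\mathcal R_j$ containing a prime factor of $n$, and it contains only one. So $n$ determines $I_1,I_2,I_3$ and $n_0$. This proves the first assertion.

An integer lying in no box either has no prime factor in some $\mathcal R_j$, or is divisible by $pp'$ for two primes $p,p'$, possibly equal, of the same block. By the upper bound sieve \cite[Theorem 2.2]{HR} and Mertens' theorem, the number of $n\le N$ of the first kind is
$$
\ll N\sum_{j\le3}\prod_{p\in\mathcal R_j}\Big(1-\frac1p\Big)\ll\delta N.
$$
By \eqref{block}, the number of the second kind is at most
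$$
N\sum_I\bigg(\sum_{p\in I}\frac1p\bigg)^2\ll N\sum_{p}\frac{\delta}{p\log p}\ll\delta N.
$$
Finally, if $n\le N$ lies in a box that is not contained in $[1,N]$, then $n>(1+3\delta)^{-3}N$. There are $O(\delta N)$ such $n$.
\end{proof}

\subsection{Boxes without cancellation}
Say that an integer is \emph{$Q$-rich} if it is divisible by at least $Q^{2/3}$ primes in $(Q,2Q]$. The next lemma shows that an interval of length $N^2$ contains few such integers, wherever it is placed. It is a form of the Johnson bound for Chinese remainder codes (compare Goldreich, Ron and Sudan \cite{GRS}).

\begin{lemma}\label{lem:rich}
Let $Q\ge\exp(\delta^{-2})$. An interval of length $N^2$ contains at most $2Q^{1/3}$ integers that are $Q$-rich.
\end{lemma}

\begin{proof}
Suppose that it contains $s=\lceil2Q^{1/3}\rceil$ distinct $Q$-rich integers $W_1,\dots,W_s$. Let $\mathcal P_i$ be the set of primes in $(Q,2Q]$ dividing $W_i$. For $i\ne j$, the primes in $\mathcal P_i\cap\mathcal P_j$ divide $W_i-W_j$, so there are at most $2\log N/\log Q\le\log N$ of them. Hence
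$$
Q\ge\Big|\bigcup_{i\le s}\mathcal P_i\Big|\ge sQ^{2/3}-\binom s2\log N\ge2Q-5Q^{2/3}\log N.
$$
This is impossible, since $\log N=\delta^{-16}$ and $Q\ge\exp(\delta^{-2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
We may assume that $f(n)=0$ when $(n,q)>1$, since this change preserves multiplicativity. By the Chinese remainder theorem there is an integer $X\equiv a\pmod q$ that is divisible by every $n\le N$ coprime to $q$. For such $n$ we have $X/n\equiv a\bar n\pmod q$. Putting $x=X/q$, we see that the sum to be estimated is
\begin{equation}\label{realsum}
\sum_{\substack{n\le N\\ P(n)>y}}f(n)e(x/n).
\end{equation}

Since $y\ge D$, an element $n$ of the box \eqref{box} satisfies $P(n)>y$ if and only if $P(n_0)>y$. Call a box $\mathcal B\subset[1,N]$ \emph{bad} if $P(n_0)>y$ and
$$
\bigg|\sum_{n\in\mathcal B}f(n)e(x/n)\bigg|\ge4\delta|\mathcal B|.
$$
By Lemma \ref{lem:boxes}, the integers outside the bad boxes contribute $O(\delta N)$ to \eqref{realsum}. It remains to count the integers in bad boxes.

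Let $\mathcal B$ be bad. Its elements satisfy $f(m\ell dn_0)=f(m)f(\ell)f(d)f(n_0)$. Hence $(n_0,q)=1$, and \eqref{large} holds with
$$
\mathcal M=I_1,\qquad\mathcal Q=I_2,\qquad\mathcal D=I_3,\qquad\alpha_m=f(m),\qquad\xi=x/n_0.
$$
Let $Q$ be the left endpoint of the interval defining $I_2$. The size conditions of Proposition \ref{prop:trilinear} follow from \eqref{block}. We obtain an integer $1\le b\le D$ and a $Q$-rich integer $w$ with $|w-bx/n_0|\le D^2$. Then $W=n_0w$ is also $Q$-rich, and
\begin{equation}\label{W}
n_0\mid W,\qquad|W-bx|\le ND^2\le N^2/2.
\end{equation}

The interval in which \eqref{W} places $W$ depends only on $b$, and not on the box. There are at most $D$ values of $b$ and at most $2\delta^{-4}$ values of $Q$. By Lemma \ref{lem:rich}, the number of pairs $(b,W)$ arising from all the bad boxes together is therefore at most
$$
D\cdot2\delta^{-4}\cdot2\exp(\delta^{-3}/3)\le D^2.
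$$
To each such pair we attach the integer
$$
h=bX-qW=q(bx-W).
$$
We have $h\equiv ab\pmod q$, and so $h\ne0$, because $(a,q)=1$ and $1\le b\le D<q$. Also $|h|\le qN^2$ by \eqref{W}. Thus $h\in\mathcal H(a)$. Moreover $n_0$ divides both $X$ and $W$, so it divides $h$.

It follows that every integer in a bad box is divisible by a prime $p\in(y,N]$ that divides one of at most $D^2$ elements of $\mathcal H(a)$. There are at most $D^2\nu(a)$ such primes, and each has at most $N/y$ multiples up to $N$. So the bad boxes contain at most
$$
D^2\nu(a)N/y\le N/D\le\delta N
$$
integers, and the theorem follows.
\end{proof}

\section{An inverse theorem for trilinear sums: Proof of Proposition \ref{prop:trilinear}}\label{sec:trilinear}

We keep the notation of Proposition \ref{prop:trilinear}, and put $M=\lfloor\delta^{-11}\rfloor$. An average over $\mathcal M$ is the mean of the averages over its $M$-element subsets. By \eqref{large} and the triangle inequality, there is thus a subset $\mathcal M_0\subset\mathcal M$ with $M$ elements for which the functions
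$$
F_\ell(t):=\frac1M\sum_{m\in\mathcal M_0}\alpha_m\,e\Big(\frac{t}{m\ell}\Big)
$$
satisfy
\begin{equation}\label{largeF}
\sum_{d\in\mathcal D}\sum_{\ell\in\mathcal Q}|F_\ell(\xi/d)|\ge4\delta|\mathcal D||\mathcal Q|.
\end{equation}
Let
$$
K:=\prod_{m\in\mathcal M_0}m\le\exp(\delta^{-13}).
$$
No prime of $\mathcal Q$ divides $K$, since every $m$ is at most $Q$. For an integer $t$, the value $F_\ell(t)$ depends only on the classes of $t$ modulo $K$ and modulo $\ell$. We show that once the first class is given, few choices of the second make $F_\ell(t)$ large. The proof is Karatsuba's moment argument \cite{Ka}, with an additional average over the modulus.

\begin{lemma}\label{lem:list}
Let $r$ be an integer. For $\ell\in\mathcal Q$, let $\lambda(\ell)$ be the number of classes $t$ modulo $K\ell$ with $t\equiv r\pmod K$ and $|F_\ell(t)|\ge\delta$. Then
$$
\sum_{\ell\in\mathcal Q}\lambda(\ell)\le\delta^{-5}Q^{5/4}.
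$$
\end{lemma}

\begin{proof}
Let $k=\lceil\log Q/(8\log(1/\delta))\rceil$. Then
\begin{equation}\label{k}
k\le\frac{\delta^{-3}}{6},\qquad\Big(\frac kM\Big)^k\le\delta^{8k}\le\frac1Q,\qquad\delta^{-2k}\le\delta^{-2}Q^{1/4}.
\end{equation}
For an integer $z$ we have
$$
F_\ell(r+Kz)=\frac1M\sum_{m\in\mathcal M_0}\alpha_m\,e\Big(\frac r{m\ell}\Big)e\Big(\frac{z\,(K/m)}{\ell}\Big).
$$
Expanding the $2k$-th power and using orthogonality in $z$, we get
\begin{equation}\label{moment}
\delta^{2k}\lambda(\ell)\le\sum_{z\bmod\ell}|F_\ell(r+Kz)|^{2k}\le\ell M^{-2k}J(\ell),
\end{equation}
where $J(\ell)$ is the number of $\mathbf m\in\mathcal M_0^{2k}$ for which $\ell$ divides the integer
$$
T(\mathbf m):=m_1\cdots m_{2k}\Big(\frac1{m_1}+\dots+\frac1{m_k}-\frac1{m_{k+1}}-\dots-\frac1{m_{2k}}\Big).
$$

Suppose that $T(\mathbf m)=0$. Then $\sum_{m\in\mathcal M_0}c_mK/m=0$, where $c_m$ is the number of occurrences of $m$ in the first half of $\mathbf m$ minus the number in the second half. Reducing modulo $m$ shows that $m\mid c_m$. As $|c_m|\le k<m$, all the $c_m$ vanish. The two halves are therefore permutations of each other, and there are at most $k!M^k$ such tuples.

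If $T(\mathbf m)\ne0$, then $|T(\mathbf m)|\le2kQ^{2k-1}\le Q^{2k}$. So at most $2k$ primes of $\mathcal Q$ divide $T(\mathbf m)$. Combining the two cases and using \eqref{k}, we find that
$$
\sum_{\ell\in\mathcal Q}J(\ell)\le Q\,k!M^k+2kM^{2k}\le3kM^{2k}.
$$
Inserting this in \eqref{moment}, and using \eqref{k} again, gives
$$
\sum_{\ell\in\mathcal Q}\lambda(\ell)\le6kQ\delta^{-2k}\le\delta^{-5}Q^{5/4}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trilinear}]
For $d\in\mathcal D$ let $t_d=\lfloor\xi/d\rfloor$. Then
$$|F_\ell(t_d)-F_\ell(\xi/d)|\le2\pi/Q\le\delta.$$
By \eqref{largeF}, the average of $|F_\ell(t_d)|$ over $\mathcal D\times\mathcal Q$ is at least $3\delta$. Call a pair $(d,\ell)$ \emph{large} if $|F_\ell(t_d)|\ge\delta$. Since $|F_\ell|\le1$, there are at least $2\delta|\mathcal D||\mathcal Q|$ large pairs.

Partition $\mathcal D$ according to the class of $t_d$ modulo $K$. The parts with fewer than $\delta|\mathcal D|/K$ elements account for at most $\delta|\mathcal D||\mathcal Q|$ pairs. Hence there is a part $\mathcal D_0$, corresponding to a class $r$ say, such that
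\begin{equation}\label{D0}
|\mathcal D_0|\ge\frac{\delta|\mathcal D|}{K}\ge\delta\exp(\delta^{-13})\ge Q,
\end{equation}
and such that $\mathcal D_0\times\mathcal Q$ contains at least $\delta|\mathcal D_0||\mathcal Q|$ large pairs.

We now count coincidences, following Gallagher \cite{Ga}. By Lemma \ref{lem:list}, the map $(d,\ell)\mapsto(\ell,\ t_d\bmod K\ell)$ takes at most $\delta^{-5}Q^{5/4}$ values on the large pairs of $\mathcal D_0\times\mathcal Q$. The Cauchy--Schwarz inequality and the bound $|\mathcal Q|\ge\delta^5Q$ therefore give
$$
\sum_{d,d'\in\mathcal D_0}\#\{\ell\in\mathcal Q:\ \ell\mid t_d-t_{d'}\}\ge\frac{(\delta|\mathcal D_0||\mathcal Q|)^2}{\delta^{-5}Q^{5/4}}\ge\delta^{17}Q^{3/4}|\mathcal D_0|^2.
$$
By \eqref{D0}, the terms with $d=d'$ contribute at most $Q|\mathcal D_0|\le|\mathcal D_0|^2$. So there are $d<d'$ in $\mathcal D_0$ such that $t_d-t_{d'}$ is divisible by at least
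$$
\delta^{17}Q^{3/4}-1\ge Q^{2/3}
$$
primes of $\mathcal Q$, where we used $Q\ge\exp(\delta^{-2})$. Take $b=d'-d$ and $w=dd'(t_d-t_{d'})$. Then $1\le b\le D$, the integer $w$ is divisible by all these primes, and
$$
|w-b\xi|=dd'\,\bigg|\Big\{\frac{\xi}{d'}\Big\}-\Big\{\frac{\xi}{d}\Big\}\bigg|\le D^2.\qedhere
$$
\end{proof}

\end{document}
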